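\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\PP{\mathbf P}
\def\OO{\mathcal O}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\mm{\overline{\mathcal M}}
\def\SS{\overline{\mathcal S}}
\def\tS{\widetilde{\mathcal S}}
\def\tC{\widetilde{\mathcal C}}
\def\KK{\mathbf K}

\begin{document}
\title[Pointed odd spin curves]{The Kodaira dimension of all moduli spaces of pointed odd spin curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Kodaira dimension of the moduli space $\SS_{g,n}^-$ of $n$-pointed odd spin curves for every $g\geq 2$ and every $n$. Exactly seven of these spaces are neither uniruled nor of general type. One of them, $\SS_{8,4}^-$, has a Calabi--Yau model, and we describe the Iitaka fibrations of the other six. In particular $\SS_{9,3}^-$ has Kodaira dimension $19$, and $\SS_{11,1}^-$ has Kodaira dimension $29$, contrary to a conjecture of Farkas and Verra.
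\end{abstract}
\maketitle

\section{Introduction}

Let $\SS_{g,n}^-$ be Cornalba's compactification of the moduli space of data $[C,\vartheta,p_1,\ldots,p_n]$, where $\vartheta$ is an odd theta-characteristic on a complex curve $C$ of genus $g$. For $n=0$ its Kodaira dimension is known: by \cite{FV1}, the space $\SS_g^-$ is uniruled for $g\leq 11$ and of general type for $g\geq 12$.

Farkas and Verra \cite{FV2} recently took up the pointed case, which enters their proof that $\SS_9^-$ is unirational. They show that $\SS_{4,10}^-$ is unirational, and that $\SS_{g,n}^-$ is of general type for $g=4,\ldots,10$ when $n$ is at least $12,11,10,7,5,4,2$ respectively. They ask whether $\SS_{8,4}^-$ and $\SS_{9,3}^-$ have Kodaira dimension zero and admit Calabi--Yau models. They also prove that $19\leq\kappa(\SS_{11,1}^-)<31$, and suggest that $19$ is the true value. We give the complete classification.

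\begin{theorem}\label{main}
For $2\leq g\leq 11$, the space $\SS_{g,n}^-$ is uniruled if $n<n(g)$ and of general type if $n>n(g)$. The number $n(g)$, and the dimension and Kodaira dimension of $\SS_{g,n(g)}^-$, are as follows:
\[
\begin{array}{|c|c|c|c|c|c|c|c|c|c|c|}\hline
g&2&3&4&5&6&7&8&9&10&11\\ \hline
n(g)&12&12&11&9&9&6&4&3&2&1\\ \hline
\dim&15&18&20&21&24&24&25&27&29&31\\ \hline
\kappa&10&18&19&16&24&20&0&19&29&29\\ \hline
\end{array}
\]
For $g\geq 12$, the space $\SS_{g,n}^-$ is of general type for all $n$.
\end{theorem}

The intermediate values have a geometric explanation. A general odd spin curve has a unique theta hyperplane $\Pi\subseteq\PP^{g-1}$, tangent to the canonical curve along the support of $\vartheta$. The marked points therefore lie in the affine space $\PP^{g-1}\setminus\Pi$.

\begin{theorem}\label{iitaka}
The space $\SS_{8,4}^-$ is birational to a projective variety with terminal singularities and torsion canonical class. In the other six exceptional cases, the Iitaka fibration of $\SS_{g,n(g)}^-$ is the Stein factorization of the map which remembers:
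\begin{enumerate}
\item for $g=2,4,5$, the marked points in $\PP^{g-1}\setminus \Pi$, up to affine transformations;
\item for $g=7$, the six pure spinors which lie over the marked points in Mukai's model of $C$ and on which the equation of $\Pi$ takes the value $1$, up to $\mathrm{Spin}_{10}\times\mathbb C^*$;
\item for $g=9$, the space $\Pi\subseteq\PP^{13}$ in Mukai's model of $C$, up to $\mathrm{Sp}_6$;
\item for $g=11$, the pair $(S,\Pi)$, where $S\subseteq \PP^{11}$ is the $K3$ surface containing $C$.
\end{enumerate}
\end{theorem}

We outline the proof. A space that is not uniruled becomes of general type after adding one point, so the main task is to understand $n=n(g)$. The lower bounds come from the divisors used in \cite{FV2}, combined with invariant theory. In genus $2$ and $3$, where pluricanonical forms need not extend to a resolution, we write down holomorphic forms of top degree instead.

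For the upper bounds we find subvarieties on which all pluricanonical forms are proportional. For $g\geq 8$ these are fibre powers of the pencils on $K3$ surfaces introduced in \cite{FV1}. For $g=2,3,4,6$ they are intersections of quadrics, by a variant of the squaring construction of \cite{FV2}. For $g=5,7$ they are varieties of curves with prescribed theta hyperplane data, and the work lies in controlling their boundary.

The answer in genus $2$ is analogous to the result of Barros and Mullane \cite{BM} on pointed hyperelliptic curves. We do not treat the even component, nor the question in \cite{FV2} about two unordered points in genus $11$.

\section{Divisors on moduli spaces of pointed odd spin curves}

\subsection{The canonical class}
Let $\mu\colon\cC^n\to\SS_g^-$ be the $n$-fold fibre power of the universal stable curve. It is the target of a birational morphism from $\SS_{g,n}^-$. Let $\omega_i$ be the relative dualizing class of the $i$-th factor, and put $\Omega=\frac1n\sum\omega_i$. This class is big, because $\omega$ is big on $\mm_{g,1}$.

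We write $\lambda,\delta_0,\delta_1,\ldots$ for the classes pulled back from $\mm_g$. Thus $\delta_0=\alpha_0+2\beta_0$, where $\beta_0$ is the ramification divisor. Set
\[
K_0=13\lambda-2\alpha_0-3\beta_0-3\delta_1-2\sum_{j\geq2}\delta_j,\qquad \KK=K_0+\omega_1+\cdots+\omega_n .
\]
Let $\tS\subseteq\SS_g^-$ be the open set of spin curves with irreducible stable model and $h^0(\vartheta)=1$, and let $\tC^n=\mu^{-1}(\tS)$. The only divisors in the complement of $\tS$ are the components of the $\delta_j$ with $j\geq1$.

Assume $n\geq2$ if $g=2$. By the canonical class formula in \cite[\S3.1]{FV2}, the difference $K_{\SS_{g,n}^-}-\KK$ is an effective boundary divisor, and it is contracted over $\tC^n$. This has two consequences.
\begin{itemize}
\item A $k$-canonical form on a resolution of $\SS_{g,n}^-$ gives a section of $k\KK$ on $\tC^n$.
\item For $g\geq4$, a section of $k\KK$ on $\cC^n$ gives a $k$-canonical form on a resolution. This is the extension theorem \cite[Proposition 3.3]{FV2}, which builds on \cite{Lu}.
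\end{itemize}
Throughout, $k$ is sufficiently divisible. The \emph{Iitaka field} is the field of ratios of pluricanonical forms of equal weight, and its transcendence degree is $\kappa$. For $g\geq4$ it contains every rational function whose polar divisor $E$ has the property that $k\KK-E$ is $\mathbb Q$-effective for some $k$.

\subsection{Effective classes}
Put $\ell=\frac1{16}\alpha_0-\frac14\lambda$. On $\tS$ this is the class of the line bundle $H^0(\vartheta)$. The square $\sigma$ of a generator of $H^0(\vartheta)$ is an abelian differential. Its zero divisor $\Sigma_i=\{\sigma(p_i)=0\}$ has class $\omega_i-2\ell$; compare \cite[Theorem 3.6]{FV2}. So $\Omega-2\ell$ is effective.

For a set $I$ of $g$ marked points, the determinant $[I]$ of the values of a basis of $H^0(\omega_C)$ is a section of $\sum_{i\in I}\omega_i-\lambda$. So $g\Omega-\lambda$ is effective when $n\geq g$. In the same way, $3\omega_1+\omega_2+\cdots+\omega_6-\lambda$ is effective for $g=7$, see \cite{Log}. Hence $h:=\Omega-\frac18\lambda$ is effective for $(g,n)=(7,6)$.

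We fix an effective $\mathbb Q$-divisor $D\sim s_g\lambda-\delta_0-\sum b_j\delta_j$ coming from $\mm_g$, as follows (see \cite{EH}, \cite{FP}).
\begin{itemize}
\item For $g=2$, we take $D=0$, with $s_2=10$ and $b_1=2$.
\item For $g=3$, it is the hyperelliptic divisor, with $s_3=9$ and $b_1=3$.
\item For $g=4,6$, it is a Petri divisor, with $s_4=\frac{17}2$ and $s_6=\frac{47}6$.
\item For $g=10$, it is the $K3$ divisor, with $s_{10}=7$.
\item Otherwise it is a Brill--Noether divisor, with $s_g=6+\frac{12}{g+1}$.
\end{itemize}
For $g\geq4$ all $b_j$ are at least $\frac72$. Finally, let $Z$ be the divisor on which $\vartheta$ has non-reduced support. By \cite{FV1}, its class is $(g+8)\lambda-\frac{g+2}4\alpha_0-2\beta_0$ minus an effective combination of the remaining boundary divisors.

For $g\leq8$ and $c=\frac32s_g-11$ we have
\begin{equation}\label{dec}
\KK=\tfrac32D+B+4(\Omega-2\ell)+c\,(g\Omega-\lambda)+(n-4-cg)\,\Omega .
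\end{equation}
For $g=2,\ldots,8$ the number $4+cg$ equals $12,\frac{23}2,11,9,\frac{17}2,\frac{23}4,4$. In particular,
\begin{equation}\label{dec7}
\KK=\tfrac32D+B+4(\Omega-2\ell)+2h\qquad\text{for }(g,n)=(7,6).
\end{equation}
For $(g,n)=(9,3)$, $(10,2)$ and $(11,1)$ we have, respectively,
\begin{equation}\label{dec9}
\begin{aligned}
\KK&=\tfrac1{14}Z+\tfrac{10}7D+B+3(\Omega-2\ell),\\
\KK&=\tfrac5{32}Z+\tfrac{43}{32}D+B+\tfrac32(\Omega-2\ell)+\tfrac1{32}\lambda+\tfrac12\Omega,\\
\KK&=\tfrac16Z+\tfrac43D+B+(\Omega-2\ell).
\end{aligned}
\end{equation}
In each formula $B$ is an effective combination of the components of the $\delta_j$ with $j\geq1$. For $g\geq4$ it contains all of them. We conclude that $\SS_{6,9}^-$ and $\SS_{10,2}^-$ are of general type.

\begin{lemma}\label{add}
If $\kappa(\SS_{g,n}^-)\geq0$, then $\SS_{g,n+1}^-$ is of general type. For $g\geq4$, the same holds as soon as $\SS_{g,n}^-$ is not uniruled.
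\end{lemma}

\begin{proof}
Let $\pi_i$ forget the $i$-th point. Take a $k$-canonical form $\eta\neq0$ on a resolution of $\SS_{g,n}^-$ and a section $\tau$ of $\omega^k$ on $\mm_{g,1}$. The relative canonical divisor of a fibration in curves can only decrease under semistable reduction \cite{Vi}. Hence $\pi_i^*\eta\otimes\tau(p_i)$ is regular on every smooth projective model of $\SS_{g,n+1}^-$. Since $\omega$ is big, the Iitaka field contains the function field of $\mm_{g,1}$, pulled back by each of the marked points. So it has maximal transcendence degree.

If $\SS_{g,n}^-$ is not uniruled, its canonical class is pseudo-effective \cite{BDPP}. The class $K_{\SS_{g,n+1}^-}-\pi_i^*K_{\SS_{g,n}^-}-\omega_i$ is effective. Averaging over $i$ shows that $K_{\SS_{g,n+1}^-}$ is big, which suffices for $g\geq4$.
\end{proof}

Uniruledness descends along the forgetful maps, whose fibres have genus at least $2$. The case $g\geq 12$ of Theorem \ref{main} follows from Lemma \ref{add} and \cite{FV1}. It therefore remains to compute $\kappa(\SS_{g,n(g)}^-)$ for $g\neq6,10$, and to prove uniruledness for
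\[
(g,n)=(2,11),\ (3,11),\ (6,8),\ (10,1).
\]

\section{Pencils of spin curves on $K3$ surfaces}

Let $5\leq g\leq11$, and let $S\subseteq\PP^g$ be a very general $K3$ surface, with $\mathrm{Pic}(S)=\mathbb ZH$. For $g\neq10$ one has $H^2(S,T_S(-H))=0$, see \cite{Be}. The moduli map from pairs $(S,C)$ to $\mm_g$ is then smooth at every nodal member of $|H|$. Consequently:
\begin{equation}\label{smooth}
\parbox{0.86\textwidth}{for $g\neq10$, the nodal curves in $|H|$ which lie in a given subset of $\mm_g$ of codimension $\geq2$ form a subset of codimension $\geq2$.}
\end{equation}

Let $C\in|H|$ be general and let $\vartheta$ be \emph{any} odd theta-characteristic on $C$. Then $h^0(\vartheta)=1$, because $C$ is Petri general \cite{La}. Moreover, the support $t_1+\cdots+t_{g-1}$ of $\vartheta$ is reduced. This is clear for $g\neq10$, where $C$ is general in moduli. For $g=10$, note that $Z$ is irreducible by \cite{KZ} and that its push-forward to $\mm_{10}$ has slope $\frac{18414}{2047}\neq7$. So $Z$ contains no component of $D$.

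The points $t_j$ span the theta hyperplane $\Pi$, and $\Pi\cap S=2(t_1+\cdots+t_{g-1})$. Following \cite{FV1}, we consider the pencil $\Gamma\subseteq|H|$ of hyperplanes containing $\Pi$. We need the following property of these pencils, also for $g=10$.

\begin{lemma}\label{pencil}
The general pencil $\Gamma$ avoids any given closed subset of $|H|$ of codimension at least $2$. It defines a curve in $\tS$ with
\[
\Gamma\cdot\lambda=g+1,\qquad \Gamma\cdot\alpha_0=4g+20,\qquad \Gamma\cdot\beta_0=g-1.
\]
\end{lemma}

\begin{proof}
Let $W$ be an irreducible component of the family of spaces $\Pi$ as above, and let $P\to W$ be the $\PP^1$-bundle formed by their pencils. We claim that the dominant map $P\to|H|$ is quasi-finite.

Suppose that the span of $C_0\in|H|$ contains a family $\Pi_u$ of such spaces, with equations $\sigma_u$ and points $t_j(u)$. The curve $C_0$ is integral. So for general $u$, either $t_j(u)$ is constant, or it is a smooth point of $C_0$ at which $\sigma_u$ has a double zero. In both cases the derivative $\dot\sigma_u$ vanishes at $t_j(u)$. These points span $\Pi_u$, so $\dot\sigma_u$ is a multiple of $\sigma_u$ and the family is constant. This proves the claim.

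It follows that $\dim W=g-1$, so a subset of $|H|$ of dimension at most $g-2$ misses the general pencil. In particular every member of $\Gamma$ has at most one node.

On each member the $t_j$ define a torsion-free theta-characteristic, and it has $h^0=1$ because the $t_j$ span $\Pi$. It fails to be locally free only on the $g-1$ members which are singular at some $t_j$. The total space has an $A_1$ point there, so each such member contributes $1$ to $\beta_0$. The remaining numbers follow from $\Gamma\cdot\lambda=g+1$ and $\Gamma\cdot\delta_0=6g+18$.
\end{proof}

Thus $\Gamma\cdot K_0=2g-24$ and $\Gamma\cdot Z=0$. For a Brill--Noether divisor $\Gamma\cdot D=0$, while for $g=10$ we have $\Gamma\cdot D=-1$. Let $f\colon\mathcal X\to\Gamma$ be the total space of the pencil, and let $\mathcal X^n$ be its $n$-fold fibre power.

\begin{lemma}\label{sections}
Let $b>0$ and $j=a+2nb$. Consider the sections of $\OO_\Gamma(a)\otimes\omega_1^b\otimes\cdots\otimes\omega_n^b$ on $\mathcal X^n$. If $j<0$, they all vanish. If $0\leq j\leq b$, they are all divisible by $\prod_i\sigma(p_i)^{b-j}$. If $j=0$, they form a space of dimension one.
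\end{lemma}

\begin{proof}
Let $F$ be the class of a fibre of $f$. The surface $\mathcal X$ is the blow-up of $S$ along $\Pi\cap S$. Its canonical class $K_{\mathcal X}=H-F$ is represented by the exceptional divisor $\{\sigma=0\}$, and $\omega_f=K_{\mathcal X}+2F$. For $j\leq b$ we obtain
\[
H^0\bigl(\omega_f^b(-(2b-j)F)\bigr)=H^0\bigl(jH+(b-j)K_{\mathcal X}\bigr)=\sigma^{b-j}\cdot H^0(S,jH).
\]
Hence $f_*\omega_f^b$ has one summand of degree $2b$ and none of higher degree. Its summands of degree at least $2b-j$ consist of multiples of $\sigma^{b-j}$. The space in question is $H^0\bigl(\Gamma,\OO_\Gamma(a)\otimes(f_*\omega_f^b)^{\otimes n}\bigr)$, and only those summands contribute to it.
\end{proof}

Recall Mukai's varieties $V\subseteq\PP^{N-1}$ for $g=7,8,9$, see \cite{M1}, \cite{M2}, \cite{M3}. They are the spinor tenfold, $G(2,6)$ and $LG(3,6)$, with groups $G=\mathrm{Spin}_{10}$, $\mathrm{SL}_6$ and $\mathrm{Sp}_6$. A general curve of genus $g$ is a section $\Lambda\cap V$, where $\Lambda\in\cG=G(g,N)$ is unique up to $G$. A general line in $\cG$ is a pencil on a general $K3$ surface. In genus $11$, a general curve lies on a unique $K3$ surface \cite{M4}.

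\medskip\noindent\emph{Proof of Theorems \ref{main} and \ref{iitaka} for $g=9,11$.}
Here $n=12-g$. By Lemma \ref{sections} with $j=0$, every function in the Iitaka field is constant on the general $\mathcal X^n$. So it is a function on $\SS_g^-$ which is constant along the pencils $\Gamma$.

Conversely, let $u$ be such a function, with polar divisor $E$ on $\tS$. By \eqref{smooth} and Lemma \ref{pencil}, the general $\Gamma$ avoids the indeterminacy locus of $u$, hence $\Gamma\cdot E=0$. The rational Picard group of $\tS$ is generated by $\lambda,\alpha_0,\beta_0$, see \cite{Ha}. Therefore the class of $E$ is a linear combination of $Z$ and $D$. Now \eqref{dec9} shows that $u$ lies in the Iitaka field.

For $g=11$ this field is thus the function field of the variety of pairs $(S,\Pi)$, which has dimension $19+10=29$.

For $g=9$, the curve sections through $\Pi$ form a $\PP^5$, whose general line is a pencil $\Gamma$. So the Iitaka field consists of the $G$-invariant functions on the variety of spaces $\Pi\subseteq \PP^{13}$. This variety has dimension $45-5=40$, and $\dim G=21$. It remains to show that a general $\Pi$ has finite stabilizer.

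For $0\neq v\in\mathfrak{sp}_6$, let $d(v)$ be the dimension of the zero locus of the vector field $v$ on $V$. By semicontinuity, $d$ is largest on the closed orbit in $\PP(\mathfrak{sp}_6)$. There the zero locus consists of the Lagrangians containing a fixed vector, so $d\leq3$.

The group $G$ has finitely many orbits on $V\times V$. Hence the triples $([v],x,x')$ with $v(x)=v(x')=0$ form a variety of dimension $20$, and the points $[v]$ with $d(v)=d$ form a set of dimension at most $20-2d$. The $8$-tuples of zeros of non-zero vector fields therefore depend on at most $20+6d\leq38$ parameters. A vector field stabilizing $\Pi$ vanishes at $t_1,\ldots,t_8$, and these points determine $\Pi$. As $38<40$, the general stabilizer is finite, and $\kappa(\SS_{9,3}^-)=19$. \hfill$\Box$

\medskip\noindent\emph{Proof of Theorems \ref{main} and \ref{iitaka} for $g=8$.}
By \eqref{dec} we have $\kappa(\SS_{8,4}^-)\geq0$. We show that the numerical dimension is zero. Since $\sum\omega_i$ is relatively ample, it suffices to bound, independently of $k$, the space of sections of $k\KK+\mu^*A+b\sum\omega_i$ on $\tC^4$, for fixed $A$ and $b$.

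The integer $j=\Gamma\cdot A+8b$ does not depend on $k$. By Lemma \ref{sections}, for large $k$ every section is divisible by $\prod\sigma(p_i)^{k+b-j}$. On $\tS$ we have $K_0+8\ell=\frac32D$. So over $\tS\setminus D$ the quotient is a section of a line bundle $L$ which does not depend on $k$.

By \eqref{smooth} and $\Gamma\cdot D=0$, there is an open set of $\cG$, with complement of codimension at least $2$, over which all odd spin structures lie in $\tS\setminus D$. Normalize $\cG$ in the cover given by these spin structures. We obtain a normal projective variety in which the complement of a subset of codimension $\geq2$ dominates $\tS\setminus D$. The vector bundle $\mu_*L$ has a finite-dimensional space of sections there. This is the required bound.

A smooth projective variety of numerical dimension zero has a terminal minimal model with torsion canonical class \cite{Dr}, \cite{Go}. \hfill$\Box$

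\medskip\noindent\emph{Proof of Theorem \ref{main} for $g=10$.}
We must show that $\SS_{10,1}^-$ is uniruled. As in \cite{FV3}, we force a divisor into the base locus and then use a second family of curves.

If $\SS_{10,1}^-$ is not uniruled, then for every rational $\epsilon>0$ there is an effective $\mathbb Q$-divisor $E\sim K_0+(1+\epsilon)\omega$ on $\tC^1$. Let $e$ be maximal such that $E-eD$ is effective. Some component of $D$ is not in the support of $E-eD$, and this component is swept out by pencils $\Gamma$. Lemma \ref{sections} gives $-4+e+2(1+\epsilon)\geq0$, that is, $e\geq2-2\epsilon$.

Now take a complete curve $T\subseteq\tS$ which passes through a general point and parametrizes smooth curves. It exists because the Satake boundary has codimension at least $2$. On the surface $\mu^{-1}(T)$ the class $\omega$ is nef, and $\omega^2=12\,T\cdot\lambda>0$. Intersecting $E-eD$ with $\omega$ gives
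\[
12(1+\epsilon)+18(13-7e)\geq0 .
\]
This is false for small $\epsilon$. \hfill$\Box$

\section{Spin curves of low genus and intersections of quadrics}

For $n>g$, let $\phi$ be the map which remembers the marked points in $\PP^{g-1}\setminus\Pi$ up to affine transformations. The expression $[I]/\prod_{i\in I}\sigma(p_i)$ is the volume of the simplex with vertices $p_i$, $i\in I$. Ratios of such volumes generate the function field of the image of $\phi$.

For $(g,n)=(4,11)$ and $(5,9)$, formula \eqref{dec} gives an effective representative of $\KK$ which contains all the $\Sigma_i$ and the zero divisors of all the $[I]$. Therefore
\begin{equation}\label{lower}
\parbox{0.86\textwidth}{for $(g,n)=(4,11)$ and $(5,9)$, the Iitaka field contains the function field of the image of $\phi$.}
\end{equation}

\subsection{Curves on del Pezzo surfaces}
Let $[C,\vartheta,p_1,\ldots,p_n]$ be general of genus $3$, $4$ or $6$. Then $C$ lies on a surface $X$, which is respectively the plane, a smooth quadric, or the quintic del Pezzo surface. The theta hyperplane cuts out a curve $R\in|K_X+C|$ with $R\cap C=2T$, where $T$ is the support of $\vartheta$.

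The curve $R$ is smooth. Since $\SS_g^-$ is irreducible, one example suffices. Take a smooth $R$ and a reduced divisor $T$ on it which spans $\langle R\rangle$ and satisfies $\OO_R(2T)=\OO_R(C)$. By Bertini's theorem, $2T$ is cut out by a smooth curve in $|C|$.

In the three cases $h^0(R,\OO_R(T))=3,4,5$, and $r:=h^0(X,-K_X)=10,9,6$. We have $C-R\sim-K_X$. So for each $z\in H^0(R,\OO_R(T))$ there is a unique $F_z\in H^0(X,\OO_X(C))$ with
\[
F_z|_R=z^2,\qquad F_z(p_1)=\cdots=F_z(p_r)=0 .
\]
It depends quadratically on $z$. The equations $F_z(p_i)=0$ for $i>r$ thus define an intersection $Y$ of $n-r$ quadrics in $\PP H^0(R,\OO_R(T))$.

The map $[z]\mapsto[F_z]$ is an immersion, and the $p_i$ are general points of $C$. Hence, in the cases below, $Y$ is smooth of codimension $n-r$ at the point corresponding to $C$. The component through this point maps generically finitely to $\SS_{g,n}^-$, since the marked points rigidify $X$. We draw four conclusions.
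\begin{itemize}
\item For $(3,11)$, $Y$ is a plane conic. So $\SS_{3,11}^-$ is uniruled.
\item For $(6,8)$, the component is a surface in an intersection of two quadrics in $\PP^4$. So $\SS_{6,8}^-$ is uniruled.
\item For $(3,12)$, the map $\phi$ is generically finite.
\item For $(4,11)$, the marked points determine $X$, so the fibres of $\phi$ are curves of genus at most one. Thus $\kappa(\SS_{4,11}^-)\leq19$, and equality holds by \eqref{lower}.
\end{itemize}

\subsection{Holomorphic forms in genus $2$ and $3$}
Holomorphic forms of top degree on the smooth locus of a variety with quotient singularities extend to any resolution \cite{FrP}.

We shall also use that the boundary divisors of $\SS_{g,n}^-$, together with $D$ when $g=3$, are linearly independent. Indeed, a unit on their complement comes from $\cS_g^-$, since the diagonals of $C^n$ are independent. For $g=2$ it is then a power of the discriminant of a quintic of weight zero, hence constant. For $g=3$ it is constant because $D$ is irreducible and positive on the complete curves which cover $\cS_3^-$.

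\medskip\noindent\emph{Proof of Theorems \ref{main} and \ref{iitaka} for $g=2$.}
Write $C$ as $y^2=F(x)$ with $\deg F=5$, so that $\vartheta$ is the point at infinity. Let $p_i=(x_i,y_i)$. For fixed distinct $x_i$, the relations $y_i^2=F(x_i)$ define a smooth complete intersection of $n-6$ diagonal quadrics in $\PP^{n-1}$. This is a fibre of $\phi$. It is Fano for $n=11$, and has trivial canonical class for $n=12$. So $\SS_{2,11}^-$ is uniruled and $\kappa(\SS_{2,12}^-)\leq10$.

For $n=12$, let $dF$ be the volume form on the space of coefficients of $F$. Consider
\[
(x_1-x_2)(x_3-x_4)(x_5-x_6)(x_7-x_8)\ dF\ \prod_{i=1}^{12}\frac{dx_i}{y_i},
\]
contracted with the Lie algebra of the group generated by the affine maps of $x$ and the scalings of $y$. The result has weight $12-12=0$ under scaling of $y$. It has weight $4-15+12-1=0$ under scaling of $x$, where the last term comes from the translation field. So it descends to a rational top form $\eta$ on $\SS_{2,12}^-$.

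On $\cS_{2,12}^-$, the divisor of $\eta$ agrees with
\[
E=\mathrm{div}\bigl([1,2][3,4][5,6][7,8]\bigr)+\Sigma_9+\cdots+\Sigma_{12}.
\]
The class of $E$ is $\sum\omega_i-4\lambda-8\ell=\KK$, and $K_{\SS_{2,12}^-}-\KK$ is an effective boundary divisor. By the independence of the boundary divisors, $\eta$ has no poles.

Permuting the points gives all ratios $(x_i-x_j)/(x_i-x_l)$ as quotients of holomorphic forms. Hence $\kappa(\SS_{2,12}^-)=10$. \hfill$\Box$

\medskip\noindent\emph{Proof of Theorem \ref{main} for $g=3$.}
Place the bitangent at infinity. Then $C$ has an affine equation $F=z(x,y)^2+F'(x,y)$, where $z$ is a quadratic form and $\deg F'\leq3$. Let $z(\cdot,\cdot)$ be the polarization of $z$, and let $a_{ijl}$ be the area of the triangle $p_ip_jp_l$. Consider
\[
z(p_1-p_2,\,p_3-p_4)\ a_{5,6,7}\ a_{8,9,10}\ dz\ dF'\ \prod_{i=1}^{12}\mathrm{Res}\,\frac{dx_i\wedge dy_i}{F(p_i)},
\]
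contracted with the Lie algebra of $\mathrm{Aff}_2\times\mathbb C^*$, where $\mathbb C^*$ scales $z$. The weight under $\mathbb C^*$ is $1+3+20-24=0$. The weight under homotheties is $4-6-20+24-2=0$, where the last term comes from the two translations. The form is invariant under $\mathrm{SL}_2$ and translations. We obtain a rational top form $\eta$ on $\SS_{3,12}^-$.

Let $u$ and $v$ be the differentials, given by $2\times2$ minors, which vanish at $p_1,p_2$ and at $p_3,p_4$ respectively. Put $Q=u(t_1)v(t_2)+u(t_2)v(t_1)$. This is a section of
\[
\omega_1+\cdots+\omega_4-2\lambda+\mu_*(\omega\cdot\Theta),
\]
where $\Theta\subseteq\cC^1$ is the closure of the locus of the points $t_j$. The divisor $\Sigma_1-2\Theta$ is effective and vertical. Hence $6\lambda-\frac12(\delta_0+\delta_1)-4\ell-\mu_*(\omega\cdot\Theta)$ is an effective boundary class. It follows that
\[
E=\mathrm{div}\bigl(Q\,[5,6,7]\,[8,9,10]\bigr)+\Sigma_{11}+\Sigma_{12}+D
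\]
becomes equivalent to $\KK$ after adding an effective boundary divisor.

Away from $D$ and the boundary, $E$ is the divisor of $\eta$. As in genus $2$, we conclude that $\eta$ has no poles. Permuting the points gives all ratios $a_{ijl}/a_{ijm}$, and $\phi$ is generically finite. So $\SS_{3,12}^-$ is of general type. \hfill$\Box$

\section{The Iitaka fibrations in genus $5$ and $7$}

\subsection{Curves with a given theta hyperplane}
For $g=5$ we fix a hyperplane $\Pi=\{x_0=0\}\subseteq\PP^4$, and let $\cG=G(3,15)$ be the Grassmannian of nets of quadrics. Let $\cH\subseteq\cG$ be the closure of the set of smooth curves having $\Pi$ as an odd theta hyperplane. The nets containing a quadric divisible by $x_0$ form a set of dimension $28$. Away from them, restriction to $\Pi$ makes $\cH$ an $\mathbb A^{15}$-bundle over a subvariety $\Xi\subseteq G(3,10)$. So $\dim\cH=32$.

For $g=7$, let $V\subseteq\PP^{15}$ be the spinor tenfold. Let $\Xi\subseteq G(6,16)$ be the closure of the set of theta hyperplanes of general curve sections, and let $\cH\to\Xi$ be the $\PP^9$-bundle of flags $\Pi\subseteq\Lambda$.

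In both cases $\Xi$ has codimension $g-1$ in its Grassmannian. A point of $\Xi$ determines a subscheme $\zeta$ of $\Pi$, namely the base scheme of the restricted net, or $\Pi\cap V$. If $\zeta$ is finite, it has even length at each point, being a limit of schemes with this property. Let $\cH^\circ\subseteq\cH$ be the open set of integral nodal curves.

\begin{proposition}\label{codim}
For $g=5$, the complement of $\cH^\circ$ has codimension at least $2$ in $\cH$. For $g=7$, the same holds over the part of $\Xi$ where $\zeta$ is finite. The normalization of $\cH^\circ$ maps to $\tS$, and $\sigma$ is the equation of $\Pi$ there.
\end{proposition}

\begin{proof}
A divisor in a general fibre of $\cH\to\Xi$ meets the general pencil $\Gamma$ contained in that fibre. By Lemma \ref{pencil}, it meets $\cH^\circ$. So it suffices to take a general point of a divisor of $\Xi$, and to show that the general curve through $\zeta$ is integral and nodal. Such a divisor has codimension $g$ in the Grassmannian.

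\emph{Step 1: for $g=5$, the scheme $\zeta$ is finite.} The nets on $\PP^3$ containing a line form an irreducible family of codimension $5$. Its general member has four reduced isolated base points, so it is not in $\Xi$. The nets containing a conic, a twisted cubic or a plane have codimension at least $7$.

\emph{Step 2: the local structure of $\zeta$.} Having a point of embedding dimension $e$ is a condition of codimension $e^2$, so $e\leq2$. If $e=2$ at $x$, then $\zeta$ is defined in a smooth surface by two equations of order at least $2$. Call $x$ \emph{degenerate} if both quadratic parts are multiples of the same square. We claim that this does not occur. For $g=5$ it is a condition of codimension $4+3=7$, so the claim is clear.

Let $g=7$. Near $x$, the variety $V$ is parametrized by $w\mapsto(1,w,\frac12w\wedge w)$ with $w\in\bigwedge^2\mathbb C^5$. The tangent space of $\zeta$ is a plane $\tau\subseteq\bigwedge^2\mathbb C^5$, and $\Pi$ projects onto a $3$-dimensional subspace $N$ of $\bigwedge^4\mathbb C^5$. The quadratic parts are given by $w\mapsto w\wedge w$ modulo $N$.

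The plane $\tau$ contains no decomposable vector, since $\zeta$ contains no line. It follows that $\mathrm{Sym}^2\tau\to\bigwedge^4\mathbb C^5$ is injective. Indeed, a relation $w_1\wedge w_2=0$ between forms of rank $4$ places both in one space $\bigwedge^2\mathbb C^4$, where every plane contains decomposable vectors. Hence $x$ is degenerate precisely when $v\wedge\tau\subseteq N$ for some $0\neq v\in\tau$.

The data $(x,\tau,[v],\Pi)$ form an irreducible family of dimension $10+16+1+26=53$, which is the dimension of our divisor. So it is enough to show that the general member of this family is not in $\Xi$. For this member, the quadratic parts span the square of the linear form on $\tau$ vanishing at $v$. The equation without quadratic part has a non-zero cubic term in the direction $v$, because $v\wedge\bigwedge^2\mathbb C^5=\bigwedge^4\mathbb C^5$. So $\zeta$ has length $6$ at $x$.

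The point $x$ is the only point of $\zeta$ in the embedded tangent space $\mathbf T_xV$. The projection $V\setminus\mathbf T_xV\to\PP^4$ is smooth, by homogeneity. The space $\Pi$ is given by a general linear lift of $N$, so Bertini's theorem shows that the remaining six points of $\zeta$ are reduced. Thus $\Pi\notin\Xi$, proving the claim.

\emph{Step 3: the general curve through $\zeta$.} As $e\leq2$ everywhere, a general surface extension containing $\zeta$ is a smooth $K3$ surface. The general member of the pencil with base scheme $\zeta$ is smooth except at the points with $e=2$, where it has nodes by Step 2. If it were reducible, the pencil would be composite, and $H$ would be a proper multiple of a class $M$. Since $M^2$ is even and $H^2\in\{8,12\}$, this forces $H=2M$ with $M^2=2$. But then $H$ is not very ample. So the general member is integral.

\emph{Step 4: the map to $\tS$.} The map $\SS_g^-\to\mm_g$ is finite, so the rational map from the normalization of $\cH^\circ$ to $\SS_g^-$ is regular. If $h^0(\vartheta)\geq3$ at some point, the products of three sections form a symmetric $3\times3$ matrix of linear forms of rank one along the integral curve $C$. The Green--Lazarsfeld construction \cite{GL} then gives $K_{3,1}(C,\omega_C)\neq0$. This group vanishes for a complete intersection of three quadrics, and for a proper linear section of $V$. So $h^0(\vartheta)=1$, and $\sigma$ defines $\Pi$ by continuity.
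\end{proof}

Let $f$ be the Pl\"ucker class on $\cG$. By adjunction $\omega_i=\OO(1)_{p_i}+f$. Hence $\lambda=5f$ for $g=5$, and $\lambda=8f$ for $g=7$. The class $D$ is trivial on $\cH^\circ$, since it comes from $\cG$ and has degree zero on $\Gamma$. So on this family \eqref{dec} reads
\begin{equation}\label{onH}
\KK=\textstyle\sum\omega_i-8\ell-c\lambda,\qquad c=1\ \text{ for }g=5,\quad c=\frac14\ \text{ for }g=7 .
\end{equation}

\subsection{Proof of Theorems \ref{main} and \ref{iitaka} for $g=5$}
For general points $p_1,\ldots,p_9\in\PP^4$, the corresponding fibre of $\phi$ is the image of $F=\cH\cap G(3,6)$, the variety of nets in $\cH$ passing through these points. We first show that $F$ is non-empty of dimension $5$.

At a general net, the conormal space of $\cH$ is spanned by the four tensors $q_j\otimes\mathrm{ev}_{t_j}$. Here $q_j$ is the quadric of the net whose restriction to $\Pi$ is singular at $t_j$. Choose nine general points on the curve. Then any three of the functionals $\mathrm{ev}_{t_j}$ are independent on the $3$-dimensional space $H^0(\omega_C^2(-\sum p_i))$. If the four tensors were dependent on the tangent space of $G(3,6)$, all the $q_j$ would be proportional. This quadric would then be singular on $\Pi$ at four spanning points, so it would contain $\Pi$, which is absurd. Hence the intersection is transverse, and $\phi$ dominates the space of affine configurations, of dimension $16$. By \eqref{lower}, $\kappa\geq16$.

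Next we show that $F\setminus\cH^\circ$ has dimension at most $3$. It suffices to check that the nets in $\cH\setminus\cH^\circ$, together with nine base points in general linear position, depend on at most $39$ parameters. There are four cases.
\begin{itemize}
\item If the base locus is a curve, Proposition \ref{codim} gives at most $30+9$.
\item If it contains a hyperplane, we get at most $10+27$.
\item If its two-dimensional part lies in a hyperplane, the net contains a plane or a quadric surface, and at most four of the points lie on that part. We get at most $24+4+9$.
\item If its two-dimensional part spans $\PP^4$, this part is a possibly degenerate cubic scroll, or two planes meeting in a point. We get at most $18+18$.
\end{itemize}

On the normalization of $F\cap\cH^\circ$ the points $p_i$ and the hyperplane $\Pi$ are constant, so $\omega_i=2\ell=f$. By \eqref{onH}, $\KK=(9-4-5)f=0$ there. This variety has only locally constant regular functions, because its complement in the normalization of $F$ has codimension at least $2$. So the Iitaka field is constant on each component of $F$, and $\kappa(\SS_{5,9}^-)=16$. \hfill$\Box$

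\subsection{Proof of Theorems \ref{main} and \ref{iitaka} for $g=7$}
Let $\widehat V\subseteq\mathbb C^{16}$ be the cone of pure spinors, and let $J=\PP(\widehat V^6)$, a variety of dimension $65$. Let $Y$ be the normalization of the space of tuples $(\Pi,\Lambda,p_1,\ldots,p_6)$ with $(\Pi,\Lambda)\in\cH^\circ$ and $p_i\in C\setminus\Pi$. Lift the $p_i$ to vectors $x_i$ on which $\sigma$ takes a common value. This defines a $G$-equivariant morphism $\psi\colon Y\to J$, with
\[
\psi^*\OO_J(1)=\omega_i-\tfrac18\lambda=h .
\]
Put $\Pi_0=\langle x_1,\ldots,x_6\rangle$, and let $\Pi_1\subseteq\Pi_0$ be the hyperplane spanned by the differences $x_i-x_j$. Then $\Pi\supseteq\Pi_1$ and $\Lambda=\Pi+\Pi_0$. For a general point of $J$, the flag $\Pi_1\subseteq\Pi_0$ is general.

\emph{The map $\psi$ is dominant.} For general $\Pi\in\Xi$, let $\xi_j$ be the equation of the hyperplane spanned by $\Pi$ and $\mathbf T_{t_j}V$. The conormal space of $\Xi$ is spanned by the six tensors $t_j\otimes\xi_j$. A curve section through $\Pi$ is singular at $t_j$ exactly when $\xi_j$ vanishes on it.

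Let $\rho$ be the rank of $\xi_1,\ldots,\xi_6$. By \cite[Proposition 3.13]{FV1}, some curve section through $\Pi$ has nodes at the $t_j$ and no other singularities. As $\Pi$ varies, these curves form a family of dimension $54+9-\rho$. On the other hand, having six linearly independent singular points imposes six independent conditions on the $63$-dimensional variety $\cG$. Hence $\rho=6$.

Therefore $\Xi$ is transverse at $\Pi$ to the $\PP^{10}$ of spaces containing a general hyperplane of $\Pi$. So a general $\Pi_1$ is contained in a general member of $\Xi$, and $\psi$ is dominant.

\emph{The lower bound.} A general point of $J$ has finite stabilizer in $G$. Indeed, the identity component of the stabilizer fixes the twelve points of $\Pi_0\cap V$, so it acts on $\Pi_0$ by scalars. The ten quadrics defining $V$ restrict injectively to $\Pi_0$ and span the standard representation. So this component acts by scalars on the standard representation, and is trivial.

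The variety $\widehat V^6$ is factorial and $G$ is semisimple. Hence ratios of invariant sections of the bundles $\OO_J(d)$ generate a field of transcendence degree $65-45=20$.

By Mukai's uniqueness theorem, an invariant section descends to a rational section of $dh$ on $\cC^6$. Every smooth non-tetragonal curve of genus $7$ is a section of $V$ \cite{M1}. So is the general irreducible nodal curve, by the smoothness of the moduli map recalled in Section 3. The descended section can therefore have poles only along $D$, along the $\Sigma_i$, and along the $\delta_j$ with $j\geq1$. Since $h$ is effective, \eqref{dec7} shows that all the ratios lie in the Iitaka field. Thus $\kappa\geq20$.

\emph{The upper bound.} A general fibre of $\psi$ is birational to the projective fourfold
\[
F=\{\Pi\in\Xi:\Pi\supseteq\Pi_1\}.
\]
The general $4$-plane $\Pi_1$ is disjoint from $V$, so $\Pi\cap V$ is finite for \emph{every} $\Pi\in F$. Also $\Pi_0\notin F$. Apply Kleiman's transversality theorem to the map $\Pi\mapsto(\Pi,\Pi+\Pi_0)$ into the flag variety. Together with Proposition \ref{codim}, it shows that $F$ maps to $\cH^\circ$ away from a subset of codimension at least $2$.

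Along $F$ the points $p_i$ are constant, and so is the line $\Lambda/\Pi\cong\Pi_0/\Pi_1$. Hence $\omega_i=2\ell=f$, and \eqref{onH} gives $\KK=(6-4-2)f=0$. As in genus $5$, the Iitaka field is constant on each component of $F$. It is $G$-invariant, so its transcendence degree is at most $20$. Thus $\kappa(\SS_{7,6}^-)=20$, which completes the proof of Theorems \ref{main} and \ref{iitaka}. \hfill$\Box$

\end{document}
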